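# A Spectral Gap Theorem for Discrete Subgroups of Products

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove a spectral gap for the Laplacian of a locally symmetric space, uniformly over all irreducible discrete subgroups of a product of at least two noncompact simple Lie groups. The volume may be infinite, and no factor is required to have property (T). The Stuck–Zimmer conjecture is a consequence.

## §0. Introduction and Outline

Let $G=G_1\times\dots\times G_k$, $k\ge2$, where the $G_i$ are connected noncompact simple Lie groups with trivial center, and let $K=\prod K_i$ be a maximal compact subgroup. Call a discrete subgroup $\Gamma<G$ *irreducible* if every projection $p_i:G\to G_i$ is injective on $\Gamma$. For lattices this is the usual notion. Put $Y=G/\Gamma$, with its (possibly infinite) Haar measure $m$, and let $\pi$ be the representation of $G$ on $L^2(Y)$. The $K$-invariant vectors form the space $L^2(K\backslash G/\Gamma)$, on which the Laplacian $\Delta\ge0$ acts.

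**Theorem 1.** *There is $c=c(G)>0$ such that, for every irreducible discrete subgroup $\Gamma$, the spectrum of $\Delta$ lies in $\{0\}\cup[c,\infty)$. If $\Gamma$ is not a lattice, it lies in $[c,\infty)$.*

Cyclic covers of hyperbolic surfaces, and their products, show that neither $k\geq 2$ nor irreducibility can be omitted. We record three applications.

**Corollary 2.** *Let $\Gamma$ be irreducible and not a lattice. Then $\Gamma$ is not co-amenable in $G$. If $\Gamma$ is torsion free, its critical exponent is at most $h-c'$, where $h$ is the volume entropy of $G/K$ and $c'=c'(G)>0$.*

**Corollary 3** (the Stuck–Zimmer conjecture). *Let a connected semisimple Lie group with trivial center, no compact factors and real rank at least two act on a standard probability space, preserving the measure. If every simple factor acts ergodically, the action is essentially free or essentially transitive.*

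Fix on each $G_i$ a symmetric $K_i$-bi-invariant probability measure $\mu_i$ with smooth compactly supported density. We take it to be the convolution square of another such measure, so that $A_i=\pi(\mu_i)\ge0$.

**Corollary 4.** *There is $\varepsilon=\varepsilon(G)>0$ such that $\|A_i|_{L^2_0(Y)}\|\le e^{-\varepsilon}$ for every $i$ and every irreducible lattice $\Gamma<G$.*

For groups with property (T), uniform bounds of this kind are due to Corlette [Co] and Leuzinger [L1]; see also Quint [Q]. The difficulty therefore lies in products of the groups $SO(n,1)$ and $SU(n,1)$. For congruence lattices, uniform bounds come from automorphic forms [Cl]. For cocompact irreducible lattices in $PSL_2(\mathbb R)^k$, Kelmer and Sarnak [KS] obtain a uniform bound outside a finite set of representations that depends on the lattice. In infinite volume, Bader, Gelander and Levit [BGL] prove a gap, without uniformity, under hypotheses on all Chabauty limits of conjugates of $\Gamma$. These hypotheses exclude spaces of unbounded injectivity radius.

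Corollary 3 was proved by Stuck and Zimmer [SZ] under property (T), and by Creutz [Cr] and Hartman and Tamuz [HT] when one factor has (T). The closest work is that of Machado and Yifrach [MY], who treat actions of irreducible lattices, and groups with a factor $PSL_2(\mathbb R)$. They use the local spectral gap theorem of [BIS], and identify escape from semisimple subgroups as the obstacle for the remaining factors.

Our starting point is the proof by Bourgain and Gamburd [BG] of the spectral gap in $SU(d)$. We retain its multi-scale and Lie algebra approach, in the following form.

(a) An eigenvalue $e^{-\varepsilon}$ costs only $\delta^{O(\varepsilon)}$ over $O(\log\frac1\delta)$ steps of the walk. Any fixed power saving at one very small scale $\delta$ therefore suffices.

(b) A noncommutative diophantine property and a pigeonhole argument on scales produce a *cluster*: exponentially many group elements whose mutual distances lie in a narrow range.

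(c) In that range the group may be replaced by its Lie algebra.

In [BG], the discretized ring theorem and escape estimates are then used to fill out the Lie algebra. In our noncompact setting we instead apply a diagonal flow, which turns the cluster into a well separated set of unipotent elements. No sum-product theorem and no escape from subgroups is needed. Since $\delta\to0$ with $\Gamma$ fixed, only exponents matter, and these depend on $G$ alone. This is the source of the uniformity.

The main step is the following.

**Proposition 5.** *There is $\varepsilon=\varepsilon(G)>0$ with the following property. Let $\Gamma<G$ be discrete, with $p_1|_\Gamma$ injective and $p_1(\Gamma)$ dense. If $\|A_1\|\ge e^{-\varepsilon}$ on $L^2(Y)$, then every vector in the spectral subspace of $A_2$ for $[e^{-\varepsilon},1]$ is $G_1$-invariant.*

Here is a summary of the proof. A vector violating the conclusion gives large correlations, along horospheres of $G_1$ expanded for time $T$, between a point and many of its $G_2$-translates. Among these translates we find a cluster. The correlations averaged over the cluster are small during a later interval of time, dictated by the scale of the cluster. We cannot prescribe this scale. However, the correlations are holomorphic in time up to a small error, so the two estimates are incompatible.

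The diophantine inequality of §4 and its proof by commutators come from [MY]; we add the uniformity of the exponent. The differential equation in §2 is used as in Ratner [R], and the Cauchy–Schwarz step of §7 is in the spirit of Venkatesh [V].

Part I (§1–§3) contains analytic estimates valid for any discrete subgroup. Part II (§4–§8) proves Proposition 5 and deduces the results above.

# Part I: Expanding Horospheres

## §1. Notation

Write $G=G_1\times G'$ and $g=(g_1,g')$. Let $\mathfrak g=\operatorname{Lie}G_1$ and $d=\dim\mathfrak g$. Groups are identified with their adjoint images, $\|\cdot\|$ is an operator norm with $\|g^{-1}\|=\|g\|$, and $\operatorname{dist}$ is a right invariant Riemannian distance.

Numbered constants $c_i,C_i$ and the exponents $\kappa,\alpha,\theta,\omega$ depend only on $G$ and the $\mu_i$. The constants implied by $\lesssim$ and by $O(\cdot)$ in error terms may depend also on $\Gamma$ and on fixed functions and compact sets.

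As $G_i$ is not amenable, there is $c_0>0$ such that $\mu_i$ has norm at most $e^{-c_0}$ on $L^2(G_i)$. Hence the densities of the convolution powers satisfy
$$\|\mu_i^{(j)}\|_\infty\lesssim e^{-c_0j}.\tag{1.1}$$

Let $2H\in\mathfrak g$ be the coroot of the highest restricted root, and put $a_t=\exp tH$. The eigenvalues of $\operatorname{ad}H$ lie in $\{0,\pm\frac12,\pm1\}$; let $\mathfrak g^j$ be the eigenspaces. Then $\mathfrak u=\mathfrak g^1$ is the highest root space, and it is central in $\mathfrak n=\mathfrak g^{1/2}\oplus\mathfrak u$. Put $N=\exp\mathfrak n$. Write $X^+$ for the $\mathfrak u$-component of $X\in\mathfrak g$, and $\mathfrak g^0=\mathbb RH\oplus\mathfrak m$ for the Killing-orthogonal decomposition.

For $W\in\operatorname{Lie}G$ put $W\Psi(y)=\frac d{ds}\Psi(\exp(sW)y)|_{s=0}$. We denote by $\mathcal S_1,\mathcal S',\mathcal S$ the $L^2$-Sobolev norms formed with derivatives along $G_1,G',G$ respectively. Their orders depend only on $G$ and may increase from line to line.

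For $\chi\in C_c^\infty(N)$ and $t\ge0$, define
$$I_t^\chi\Psi(y)=\int_N\chi(u)\Psi(a_tuy)\,du .$$
These operators are uniformly bounded on $L^2(Y)$. Differentiation and integration by parts give
$$\partial_tI_t^\chi\Psi=I^\chi_t(H\Psi),\qquad I_t^\chi(W\Psi)=e^{-jt}I_t^{\chi_W}\Psi\quad(W\in\mathfrak g^j,\ j>0),\tag{1.2}$$
where $\chi_W$ is a derivative of $\chi$. We fix one $\chi\ge0$ with $\int\chi=1$ and $\chi(1)>0$, and write $I_t$ for the corresponding operator.

## §2. Dependence on Time

We use the following form of the decay of matrix coefficients [KM, Theorem 3.4]. If a family of unitary representations of $G_1$ is isolated from the trivial representation, then there is $b>0$ such that, uniformly in the family,
$$|\langle\pi(g)\Psi,\Psi'\rangle|\lesssim\|g\|^{-b}\mathcal S_1(\Psi)\mathcal S_1(\Psi').\tag{2.1}$$

**Lemma 2.2.** *There are $0<\kappa\le\frac14$ and a bounded operator $\Lambda\ge0$ on $L^2(Y)$, commuting with $G$, such that for every $\chi$ and every smooth vector $\Psi$*
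$$\|I_t^\chi(W\Psi)\|_2\lesssim e^{-\kappa t}\mathcal S_1(\Psi)\qquad(W\in\mathfrak m),\tag{2.3}$$
$$\|I^\chi_t(H\Psi)+\Lambda I^\chi_t\Psi\|_2\lesssim e^{-\kappa t}\mathcal S_1(\Psi).\tag{2.4}$$

**Proof.** Consider first a subrepresentation on which (2.1) holds. There
$$\|I_t^\chi\Psi\|_2^2=\iint\chi(u)\overline{\chi(u')}\,\langle\pi(a_tu'u^{-1}a_{-t})\Psi,\Psi\rangle\,du\,du'.$$
The pairs with $|\log(u'u^{-1})|<e^{-t/4}$ have measure $\lesssim e^{-t/4}$. For the others, the conjugated element has logarithm of size $\gtrsim e^{t/4}$, hence exponentially large norm. Therefore
$$\|I_t^\chi\Psi\|_2\lesssim e^{-\kappa t}\mathcal S_1(\Psi),\tag{2.5}$$
which implies (2.3) and (2.4) with $\Lambda=0$.

If $G_1$ has rank at least two, property (T) gives (2.1), with $b=b(G_1)$, on the complement of the $G_1$-invariant vectors. On invariant vectors the lemma is trivial.

Let now $G_1$ have rank one, so that $M=\exp\mathfrak m$ is compact. Let $-\Delta_1$ be the Casimir operator of $G_1$, normalized so that $H$ has length one. It is self-adjoint and commutes with $G$. We have
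$$-\Delta_1=H^2+2\rho H-\Delta_M+2\sum_iE_iF_i.\tag{2.6}$$
Here $2\rho=\operatorname{Tr}(\operatorname{ad}H|_{\mathfrak n})\ge1$, $\Delta_M\ge0$ is the Casimir operator of $M$, and $E_i\in\mathfrak n$, $F_i\in\mathfrak g^{-1/2}\oplus\mathfrak g^{-1}$ are dual bases.

Fix $0<\lambda_*<\rho^2$, smaller than half of every positive eigenvalue of $\Delta_M$ on $L^2(M)$. Let $\mathcal H_0$ be the closed $G_1$-span of the $K_1$-invariant vectors with $\Delta_1$-spectrum in $[0,\lambda_*]$. This space is $G$-invariant, and $0\le\Delta_1\le\lambda_*$ on it.

On $\mathcal H_0^\perp$, the $K_1$-invariant vectors have $\Delta_1\ge\lambda_*$. Representations with this property are isolated from the trivial one, since smoothing an almost invariant vector produces a $K_1$-invariant vector almost annihilated by $\Delta_1$. So (2.5) holds on $\mathcal H_0^\perp$, with $\kappa=\kappa(G_1)$.

On $\mathcal H_0$ put $\Lambda=\rho-\sqrt{\rho^2-\Delta_1}$. Take $\Psi\in\mathcal H_0$ with $\Delta_M\Psi=\tau\Psi$. Put $\Phi(t)=I_t^\chi\Psi$ and $s=\rho-\sqrt{\rho^2+\tau-\Delta_1}$, a bounded self-adjoint operator on $\mathcal H_0$. Since $s(2\rho-s)=\Delta_1-\tau$, (1.2) and (2.6) give
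$$\|(\partial_t+2\rho-s)(\partial_t+s)\Phi\|_2\lesssim e^{-t/2}\mathcal S_1(\Psi).$$
As $2\rho-s\ge\rho\ge\frac12$, integration shows that $R=(\partial_t+s)\Phi$ satisfies
$$\|R(t)\|_2\lesssim(1+\tau)e^{-t/4}\mathcal S_1(\Psi).$$

For $\tau=0$ this is (2.4), and (2.3) holds because $W\Psi=0$. For $\tau>0$, the operator $s$ is bounded above by a negative constant. Since $\Phi$ is bounded,
$$\Phi(t)=-\int_t^\infty e^{(t'-t)s}R(t')\,dt',$$
and (2.5) follows with an extra factor $1+\tau$. The components of a smooth vector decay faster than any power of $\tau$ in each Sobolev norm. We may therefore sum over $\tau>0$ after increasing the order of $\mathcal S_1$. As $H$ and $\mathfrak m$ commute with $\Delta_M$, this gives (2.3) and (2.4) on these components too. ∎

Integrating (2.4), and using $\Lambda\ge0$, we obtain

**Proposition 6.** *For $t\ge t_0\ge0$,*
$$\|I_t\Psi-e^{-(t-t_0)\Lambda}I_{t_0}\Psi\|_2\lesssim e^{-\kappa t_0}\mathcal S_1(\Psi).$$

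The point of the next bound is that its main term involves no derivatives along $G_1$.

**Proposition 7.** *For $y$ in a fixed compact subset of $Y$,*
$$|I_t\Psi(y)|\lesssim\mathcal S'(\Psi)+e^{-\kappa t}\mathcal S(\Psi).$$

**Proof.** By Sobolev embedding, it suffices to bound boundedly many derivatives of $I_t\Psi$ in $L^2$. Let $(W_j)$ be a basis of $\mathfrak g^{\le0}\oplus\operatorname{Lie}G'$ consisting of $H$ and of vectors from $\mathfrak m$, $\mathfrak g^{-1/2}$, $\mathfrak g^{-1}$, $\operatorname{Lie}G'$. For $W\in\operatorname{Lie}G$, expand $\operatorname{Ad}(u)W$ along $\mathfrak n$ and the $W_j$, and integrate the $\mathfrak n$-part by parts. This gives
$$W(I_t^\chi\Psi)=I_t^{\chi_0}\Psi+\sum_jI_t^{\chi_j}\big((\operatorname{Ad}(a_t)W_j)\Psi\big),$$
with $\chi_0,\chi_j$ independent of $t$.

Iterate this identity. Terms containing a vector from $\mathfrak g^{<0}$ have norm $\lesssim e^{-t/2}\mathcal S(\Psi)$. The others have the form $I_t^{\chi'}(D_0H^nD'\Psi)$, with $D_0$ a monomial in $\mathfrak m$ and $D'$ a monomial in $\operatorname{Lie}G'$. If $D_0\ne1$, apply (2.3). If $D_0=1$, then by (2.4) the term equals $(-\Lambda)^nI_t^{\chi'}(D'\Psi)$, up to $O(e^{-\kappa t}\mathcal S(\Psi))$. ∎

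## §3. Two Lemmas

A derivative along $\mathfrak u$ decorrelates under $\exp\mathfrak u$ even in the absence of a spectral gap.

**Lemma 3.1.** *For $Z,U\in\mathfrak u$ with $U\ne0$, and smooth vectors $\psi,\psi'$,*
$$|\langle\pi(\exp U)Z\psi,\psi'\rangle|\lesssim |Z|\,|U|^{-1}\mathcal S_1(\psi)\mathcal S_1(\psi').$$

**Proof.** The vector $U$ belongs to an $\mathfrak{sl}_2$-triple with neutral element $2H$, so $\operatorname{ad}U$ maps $\mathfrak g^0$ onto $\mathfrak u$. By compactness and scaling, there is $W\in\mathfrak g^0$ with $[U,W]=Z$ and $|W|\lesssim|Z|/|U|$. Then $\operatorname{Ad}(\exp U)W=W+Z$, and $[U,Z]=0$. Hence
$$\pi(\exp U)Z=\pi(\exp U)W-W\pi(\exp U),$$
and the bound follows. ∎

Given $C_1>4$, let $\mathcal D_T\subset\mathbb C$ be the disc with diameter $[\frac34T,(C_1+1)T]$.

**Lemma 3.2.** *Given $C_1$ and $\theta>0$, there is $\omega>0$ such that the following holds for large $T$. If $F$ is holomorphic on $\mathcal D_T$ with $|F|\le1$, and $J\subset[3T,C_1T]$ is an interval of length $\theta T$, then*
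$$|F(T)|\le2\Big(\int_J|F|^2\Big)^{\omega}.$$

**Proof.** Put $b=\max_J|F|$. Cauchy's estimate gives $|F'|\le1$ on $J$, so $b^3\le8\int_J|F|^2$. By the two-constants theorem, $|F(T)|\le b^{3\omega}$ whenever $3\omega$ is at most the harmonic measure of $J$ in $\mathcal D_T\setminus J$, seen from $T$. That measure is invariant under scaling. It is bounded below because $T^{-1}J$ contains one of finitely many fixed intervals. ∎

# Part II: Analysis on $G/\Gamma$

In §4–§7, $\Gamma$ satisfies the hypotheses of Proposition 5, and $\varepsilon$ is small in terms of $G$. For quantities depending on a large parameter $T$, we write
$$P\preccurlyeq Q\quad\text{if}\quad P\le e^{C\varepsilon T}Q\ \text{ for all large }T,\ \text{ with }C=C(G).$$
This notation absorbs powers of $T$ and all constants depending on $\Gamma$.

## §4. Returns and a Diophantine Property

Choose $0\ne\psi\in C_c(Y)$ with $\|A_1\psi\|_2\ge e^{-2\varepsilon}\|\psi\|_2$. By Jensen's inequality, $\langle A_1^{2j}\psi,\psi\rangle\ge e^{-4\varepsilon j}\|\psi\|_2^2$. Hence, for a $K_1$-invariant compact set $\Omega\supset\operatorname{supp}\psi$,
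$$\int m(\Omega\cap g\Omega)\,d\mu_1^{(2j)}(g)\gtrsim e^{-4\varepsilon j}\qquad(j\ge1).\tag{4.1}$$

After enlarging $\Omega$, there are arbitrarily large $T$ with
$$m(\Omega\cap a_T\Omega)\succcurlyeq1.\tag{4.2}$$
Indeed, suppose that $G_1$ has rank one. By (1.1), the union of the sets $K_1a_tK_1$ with $0\le t\le c_1j$ has $\mu_1^{(2j)}$-measure $\lesssim e^{-c_0j}$, for a small $c_1>0$. So (4.1) yields $T\ge c_1j$ with $m(\Omega\cap a_T\Omega)\gtrsim e^{-4\varepsilon j}$. In higher rank, property (T) provides a $G_1$-invariant set of finite positive measure, and it suffices that $\Omega$ contain two thirds of it.

From now on, $T$ tends to infinity along a sequence satisfying (4.2).

**Lemma 4.3** (cf. [MY]). *For all $\gamma\in\Gamma\setminus\{1\}$, $\ \operatorname{dist}(\gamma_1,1)\gtrsim\|\gamma'\|^{-C_0}$.*

**Proof.** In this proof $C$ denotes constants depending only on $G$. Take a compact set $Q\subset G$ with $\Omega\subset Q\Gamma$. Suppose that $h\in Q$, $g\in\operatorname{supp}\mu_1^{(2j)}$ and $gh\Gamma\in\Omega$. Then $gh\in Q\eta$ for some $\eta\in\Gamma$ with $\|\eta'\|\lesssim1$ and $\|\eta_1\|\lesssim e^{Cj}$. For given $h$ and $\eta$, such $g$ have measure $\lesssim e^{-2c_0j}$ by (1.1). Thus (4.1) yields $\gtrsim e^{c_0j}$ such elements $\eta$. Two of them are close in $G'$, and their quotient $\xi\ne1$ satisfies
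$$\operatorname{dist}(\xi',1)\lesssim e^{-c_0j/\dim G'},\qquad\|\xi_1\|\lesssim e^{Cj}.\tag{4.4}$$

Since $p_1(\Gamma)$ is dense, there is a finite set $L\subset\Gamma$ such that the conjugations by $p_1(L)$ and by $G_1$ span the same space of operators on $\operatorname{End}\mathfrak g$. The $L$-conjugates of $\xi$ also satisfy (4.4).

Given $\gamma$, take the least $j$ for which $\|\gamma'\|^2e^{-c_0j/\dim G'}$ is below a small constant depending on $\Gamma$. The commutators of $\gamma$ with the $L$-conjugates of $\xi$ are then close to $1$ in $G'$. If $\operatorname{dist}(\gamma_1,1)$ is below a small multiple of $e^{-2Cj}$, they are also close to $1$ in $G_1$, and hence trivial by discreteness. In that case $\gamma_1$ commutes with every $G_1$-conjugate of $\xi_1\ne1$. Since $G_1$ is simple with trivial center, $\gamma_1=1$, and so $\gamma=1$. ∎

Put
$$\ell=\lceil16dT/c_0\rceil,\qquad\mu=\mu_2^{(\ell)}.$$

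**Lemma 4.5.** *There is $C_1>4$ with the following property. Fix a compact set $Q\subset G$, and let $T$ be large and $y\in Y$ arbitrary. For $g\in\operatorname{supp}\mu$ with $gy\in Q\Gamma$, choose measurably $\beta(g)\in Q$ with $gy=\beta(g)\Gamma$. Let $\sigma$ be the image of $\mu$, restricted to these $g$, under $g\mapsto\beta(g)_1$. Then $\sigma$ is supported on an $e^{-C_1T}$-separated set, and its atoms have mass $\lesssim e^{-16dT}$.*

**Proof.** For two such elements $g,\tilde g$, we have $\gamma=\beta(\tilde g)^{-1}\tilde gg^{-1}\beta(g)\in\Gamma$. Here $\gamma_1=\beta(\tilde g)_1^{-1}\beta(g)_1$ and $\|\gamma'\|\lesssim e^{C\ell}$ with $C=C(G)$. If $\gamma\ne1$, Lemma 4.3 gives the separation. If $\gamma=1$, then $\tilde gg^{-1}\in QQ^{-1}$, so (1.1) bounds the atoms. ∎

## §5. The Lower Bound

Assume that Proposition 5 fails. Then the spectral subspace of $A_2$ for $[e^{-\varepsilon},1]$ contains a real function $f_0$ which is not $G_1$-invariant. Put
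$$f=\pi(\varphi)A_2f_0,\qquad f_\ell=\pi(\varphi)A_2(A_2^{-\ell}f_0),$$
where $\varphi$ is a smooth approximate identity on $\prod_{i\ne2}G_i$, chosen so that $f$ is not $G_1$-invariant. These are real smooth vectors, and
$$f=\pi(\mu)f_\ell,\qquad\mathcal S(f_\ell)\lesssim e^{\varepsilon\ell}\preccurlyeq1.\tag{5.1}$$

Fix $0\ne Z\in\mathfrak u$. The conjugates of $Z$ span $\mathfrak g$, so after translating $f$ and $f_\ell$ by a fixed element of $G_1$ we have $Zf\ne0$. Choose $0\le\zeta\in C_c^\infty(Y)$ with $\zeta Zf\ne0$, and define the test function
$$v=-Z(\zeta Zf)\in C_c^\infty(Y).$$

**Lemma 5.2.** *There are compact sets $\Omega_1,\Omega_2$, independent of $T$, and a set $\mathcal B\subset\Omega_1\cap a_T\Omega_2$, such that $m(\mathcal B)\succcurlyeq1$ and $I_T(fv)\succcurlyeq1$ on $\mathcal B$.*

**Proof.** Every $G'$-orbit in $Y$ is dense, because $p_1(\Gamma)$ is dense. So $\Omega$ is covered by finitely many $G'$-translates of any nonempty open set $O$. As $G'$ commutes with $a_T$, (4.2) gives a compact set $\Omega_O$ with
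$$m(O\cap a_T\Omega_O)\succcurlyeq1.\tag{5.3}$$

We have $fv=\zeta(Zf)^2-Z(f\zeta Zf)$. By (1.2), the second term contributes $O(e^{-T})$ to $I_T(fv)$ at every point. Choose $O$ and a symmetric identity neighborhood $\mathcal V\subset G$ such that $\zeta(Zf)^2\gtrsim1$ on $\mathcal VO$.

Let $N_0\subset N$ and $B\subset G$ be small compact identity neighborhoods. For $u\in N_0$ and $g\in B$, write $ug^{-1}=pu'$, with $u'\in N$ and $p\in\exp(\mathfrak g^{\le0}\oplus\operatorname{Lie}G')$ both near $1$. If $N_0$ and $B$ are small enough, then $a_Tpa_{-T}\in\mathcal V$ for all $T\ge0$, $\chi(u')\gtrsim1$, and $u\mapsto u'$ is injective with Jacobian at least $\frac12$.

By (5.3) and Fubini's theorem, there is $z_T\in N_0^{-1}\Omega_O$ such that $\{u\in N_0:a_Tuz_T\in O\}$ has measure $\succcurlyeq1$. For such $u$, and $z=gz_T$ with $g\in B$,
$$a_Tu'z=(a_Tpa_{-T})^{-1}a_Tuz_T\in\mathcal VO.$$
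Hence $I_T(fv)\succcurlyeq1$ on $Bz_T$, which lies in $\Omega_1=BN_0^{-1}\Omega_O$.

By compactness, $Bz_T$ contains one of finitely many fixed nonempty open sets $O_j$. Take $\Omega_2=\bigcup_j\Omega_{O_j}$ and $\mathcal B=Bz_T\cap a_T\Omega_2$, and apply (5.3) again. ∎

Equip $Y\times G_2$ with the measure $\nu=m\otimes\mu$, and define the correlations
$$k_t(y,g)=\int_N\chi(u)f_\ell(a_tuy)\,v(a_tugy)\,du=I_t\big(f_\ell\cdot(v\circ g)\big)(y).$$
Since $g$ commutes with $G_1$, we have $\mathcal S_1(f_\ell\cdot(v\circ g))\preccurlyeq1$ uniformly in $g$. Let $\Lambda$ act in the variable $y$, and put
$$F_{y,g}(z)=\big(e^{-(z-T/2)\Lambda}k_{T/2}\big)(y,g).$$
As $\Lambda$ is bounded, the exponential series defines an entire function of $z$ for $\nu$-almost every $(y,g)$.

**Lemma 5.4.** *There is a set $\mathcal A\subset Y\times G_2$ with $\nu(\mathcal A)\succcurlyeq1$, whose projection to $Y$ lies in a set of measure $\preccurlyeq1$, and on which*
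$$gy\in\mathcal B,\qquad\operatorname{Re}F_{y,g}(T)\succcurlyeq1,\tag{5.5}$$
$$\sup_{\mathcal D_T}|F_{y,g}|\preccurlyeq1,\qquad\int_T^{C_1T}I_t(f_\ell^2)(y)\,dt\preccurlyeq1,\tag{5.6}$$
$$\int_T^{C_1T}|k_t(y,g)-F_{y,g}(t)|^2dt\le e^{-\kappa T/2}.\tag{5.7}$$

**Proof.** The set $\{gy\in\mathcal B\}$ has $\nu$-measure $m(\mathcal B)\lesssim1$. Substituting $z=gy$ and using (5.1),
$$\int_{\{gy\in\mathcal B\}}k_T\,d\nu=\int_{\mathcal B}I_T(fv)\,dm\succcurlyeq1.$$
Also $\|k_T\|_{L^2(\nu)}\preccurlyeq1$. By Cauchy–Schwarz, there is a set $\mathcal A_0$ with $\nu(\mathcal A_0)\succcurlyeq1$ on which $gy\in\mathcal B$ and $k_T\succcurlyeq1$. On its projection to $Y$ we have $I_T|f_\ell|\succcurlyeq1$. By Chebyshev's inequality, this confines the projection to a set of measure $\preccurlyeq1$.

For $\operatorname{Re}z\ge T/2$ we have $\int|F_{y,g}(z)|^2d\nu\preccurlyeq1$, because $\Lambda\ge0$. By the mean value inequality, $\int\sup_{\mathcal D_T}|F_{y,g}|^2d\nu\preccurlyeq1$. Moreover $\int I_t(f_\ell^2)\,dm=\|f_\ell\|_2^2\preccurlyeq1$. So (5.6) holds outside a set of measure $\nu(\mathcal A_0)/4$.

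Finally, Proposition 6 with $t_0=T/2$ gives
$$\int|k_t(y,g)-F_{y,g}(t)|^2d\nu\preccurlyeq e^{-\kappa T}\qquad(t\ge T).$$
Hence (5.7) and $|k_T-F_{y,g}(T)|\le e^{-\kappa T/4}$ hold outside a set of measure $\preccurlyeq e^{-\kappa T/2}$. For small $\varepsilon$, removing the exceptional sets from $\mathcal A_0$ gives $\mathcal A$. ∎

## §6. Construction of a Cluster

Fix a compact identity neighborhood $Q_1\subset G_1$. For $|X|=1$, the functions $h\mapsto|(\operatorname{Ad}(h)X)^+|^2$ are real analytic and not identically zero, and they form a compact subset of a finite dimensional space. Their orders of vanishing on $Q_1$ are therefore bounded. The standard sublevel set estimate gives $c_2>0$ with
$$\big|\{h\in Q_1:|(\operatorname{Ad}(h)X)^+|<\delta|X|\}\big|\lesssim\delta^{c_2}\qquad(X\in\mathfrak g,\ \delta>0).\tag{6.1}$$

Put $\alpha=\min(1,\,d/C_1,\,c_2/3)$ and $w=\theta T$, where $0<\theta\le\min(\kappa,\frac1{16})$ will be fixed in §7. A *cluster of scale $r$* is a set of $\lfloor e^{\alpha w}\rfloor$ elements of $G_1$ whose mutual distances lie in $[\frac12e^{-r-w},e^{-r}]$.

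The next lemma is the pigeonhole argument on scales from [BG, proof of Corollary 8].

**Lemma 6.2.** *Let $T$ be large, and let $\mathcal R$ be an $e^{-C_1T}$-separated subset of a fixed compact set in $G_1$, with $|\mathcal R|\ge e^{8dT}$. Then $\mathcal R$ contains a cluster of some scale $r\in[4T,C_1T]$.*

**Proof.** Let $n(r)$ be the least number of sets of diameter at most $e^{-r}$ needed to cover $\mathcal R$. Then $n(4T)\lesssim e^{4dT}$, and $n(r)=|\mathcal R|$ for $r>C_1T$. If there is no cluster of scale $r$, choosing a maximal $\frac12e^{-r-w}$-separated subset of $\mathcal R$ in each covering set shows that $n(r+w)\le e^{\alpha w}n(r)$. If this held for all $r\in[4T,C_1T]$, we would get $|\mathcal R|\lesssim e^{4dT+\alpha C_1T}\le e^{5dT}$. ∎

**Lemma 6.3.** *There are $y\in Y$, $r\in[4T,C_1T]$ and a finite set $S\subset G_2$ with $|S|\succcurlyeq e^{\alpha w}$, such that $(y,g)\in\mathcal A$ for all $g\in S$, and*
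$$gy=a_T\exp(X_g)a_{-T}\,b_g\,z_*\qquad(g\in S).\tag{6.4}$$
*Here $z_*\in\Omega_1$, the $b_g$ lie in a fixed compact subset of $G'$, and the $X_g\in\mathfrak g$ satisfy*
$$|X_g|\lesssim e^{-r},\qquad|X_g^+-X_{\tilde g}^+|\gtrsim e^{-r-2w}\quad(g\ne\tilde g).\tag{6.5}$$

**Proof.** *(i) Choice of a base point.* Put $P(y)=\mu\{g:(a_Ty,g)\in\mathcal A\}\le1$. By Lemma 5.4, $\int P\,dm\succcurlyeq1$, and $P$ vanishes outside a set of measure $\preccurlyeq1$. Hence $P\succcurlyeq1$ on a set $\mathcal E$ with $m(\mathcal E)\succcurlyeq1$.

If $(a_Ty,g)\in\mathcal A$, then $gy\in\Omega_2$. Put $\Omega_3=Q_1^{-1}\Omega_2$. Every $y\in Q_1^{-1}\mathcal E$ then satisfies $\mu\{g:gy\in\Omega_3\}\succcurlyeq1$. The left side has integral $m(\Omega_3)$ over $Y$, so $Q_1^{-1}\mathcal E$ lies in a set of measure $\preccurlyeq1$. By Fubini's theorem, there is $y_0$ with
$$\int_{Q_1}P(hy_0)\,dh\succcurlyeq1.\tag{6.6}$$

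*(ii) Choice of a cluster.* Apply Lemma 4.5 at $y_0$, with $Q\Gamma\supset\Omega_3$. For $h\in Q_1$, let $\mathcal R_h$ be the set of $\beta\in\operatorname{supp}\sigma$ such that
$$\mu\{g:\beta(g)_1=\beta,\ (a_Thy_0,g)\in\mathcal A\}>0.$$
Then $\sigma(\mathcal R_h)\ge P(hy_0)$.

We decompose $\sigma$ as follows. As long as the support has at least $e^{8dT}$ points, choose a cluster in it by Lemma 6.2, and subtract the largest possible multiple of the uniform measure on that cluster. Each step removes a point from the support. Thus $\sigma$ is a nonnegative combination of uniform measures on clusters, of total mass at most one, plus a remainder of mass $\lesssim e^{-8dT}$. By (6.6), some cluster $\Sigma$, of a scale $r\in[4T,C_1T]$, satisfies
$$\int_{Q_1}|\mathcal R_h\cap\Sigma|\,dh\succcurlyeq|\Sigma|.\tag{6.7}$$

*(iii) Choice of $h$.* By (6.1), outside a set of $h$ of measure $\lesssim|\Sigma|^2e^{-c_2w}\le e^{-c_2w/3}$, we have
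$$\big|\big(\operatorname{Ad}(h)\log(\beta\tilde\beta^{-1})\big)^+\big|\gtrsim e^{-r-2w}\quad\text{for all }\beta\ne\tilde\beta\text{ in }\Sigma.\tag{6.8}$$
For small $\varepsilon$, (6.7) therefore provides $h$ satisfying (6.8) with $|\mathcal R_h\cap\Sigma|\succcurlyeq|\Sigma|$.

Put $y=a_Thy_0$. Form $S$ by choosing, for each $\beta\in\mathcal R_h\cap\Sigma$, one $g$ with $\beta(g)_1=\beta$ and $(y,g)\in\mathcal A$. Fix $g_*\in S$, and set
$$z_*=g_*y,\qquad X_g=\operatorname{Ad}(h)\log\big(\beta(g)_1\beta(g_*)_1^{-1}\big),\qquad b_g=\beta(g)'\big(\beta(g_*)'\big)^{-1}.$$
Then $z_*\in\mathcal B\subset\Omega_1$, and (6.4) holds because $gy=a_Th\beta(g)\Gamma$. Finally,
$$X_g-X_{\tilde g}=\operatorname{Ad}(h)\log\big(\beta(g)_1\beta(\tilde g)_1^{-1}\big)+O(e^{-2r}),$$
so (6.8) gives (6.5). ∎

## §7. The Upper Bound

Let $t$ lie in the interval
$$J=[\,r-T+3w,\ r-T+4w\,]\subset[3T,C_1T],$$
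and put $U_g=e^{t+T}X_g^+\in\mathfrak u$. By (6.5),
$$|U_g|\lesssim e^{4w},\qquad|U_g-U_{\tilde g}|\gtrsim e^{w}\quad(g\ne\tilde g).\tag{7.1}$$

Write
$$\exp X_g=\exp\big(X_g-X_g^++O(e^{-2r})\big)\exp X_g^+,$$
and conjugate by $a_tua_T$, where $u\in\operatorname{supp}\chi$. The second factor becomes exactly $\exp U_g$, since $\mathfrak u$ is central in $\mathfrak n$. The map $\operatorname{Ad}a_T$ expands $X_g-X_g^+$ by a factor $\lesssim e^{T/2}$. So the first factor ends up within $O(e^{t+T/2-r})=O(e^{-T/4})$ of the identity. As $v\in C_c^\infty(Y)$, (6.4) gives
$$v(a_tugy)=v\big(\exp(U_g)b_g\,a_tuz_*\big)+O(e^{-T/4}).$$

Define
$$V(z)=\frac1{|S|}\sum_{g\in S}v\big(\exp(U_g)b_gz\big).$$
By Cauchy–Schwarz,
$$\Big|\frac1{|S|}\sum_{g\in S}k_t(y,g)\Big|^2\lesssim I_t(f_\ell^2)(y)\,\Big(I_t(V^2)(z_*)+e^{-T/2}\Big).\tag{7.2}$$

We estimate $I_t(V^2)(z_*)$ by Proposition 7. Recall that $v$ is a $Z$-derivative. Any derivative of $V$ along $G'$, of order zero or of a fixed positive order, is therefore an average of functions $\pi(\exp(-U_g))Z\psi_g$, where the $\psi_g$ have bounded Sobolev norms. Expanding the square of its $L^2$-norm, Lemma 3.1 and (7.1) give
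$$\mathcal S'(V)^2\lesssim|S|^{-1}+e^{-w}\preccurlyeq e^{-\alpha w}.$$
These derivatives are also uniformly bounded, so $\mathcal S'(V^2)\lesssim\mathcal S'(V)\preccurlyeq e^{-\alpha w/2}$.

On the other hand, (7.1) gives $\mathcal S(V^2)\lesssim e^{C_2w}$, where $C_2$ depends only on the order of the Sobolev norm in Proposition 7. Fix
$$\theta=\min\big(\kappa,\ \tfrac1{16},\ \kappa/C_2\big).$$
Since $t\ge3T$ and $z_*\in\Omega_1$, Proposition 7 yields
$$I_t(V^2)(z_*)\preccurlyeq e^{-\alpha w/2}+e^{-2\kappa T}\preccurlyeq e^{-\alpha\theta T/2},\tag{7.3}$$
uniformly for $t\in J$.

Now consider the entire function $F=|S|^{-1}\sum_{g\in S}F_{y,g}$. By (5.5) and (5.6),
$$|F(T)|\succcurlyeq1,\qquad\sup_{\mathcal D_T}|F|\preccurlyeq1.$$
By (7.2), (7.3), (5.6) and (5.7),
$$\int_J|F(t)|^2dt\preccurlyeq e^{-\alpha\theta T/2}.$$
Lemma 3.2, applied to $F/\sup_{\mathcal D_T}|F|$, gives
$$1\preccurlyeq e^{-\omega\alpha\theta T/2}.\tag{7.4}$$

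Let us review the order of the choices. The constants $c_0,c_1,c_2,\kappa,C_0,C_1,C_2$, and with them $\alpha,\theta,\omega$, are determined by $G$. So are the constants implicit in our finitely many uses of $\preccurlyeq$. Next $\varepsilon$ is chosen small in terms of these. Only then are $\Gamma$ and $f_0$ given, and finally $T\to\infty$. With this choice (7.4) is false, and Proposition 5 is proved. ∎

## §8. Proof of Theorem 1 and of the Corollaries

Take $\varepsilon<c_0$ so small that Proposition 5 holds for every ordering of the factors. We use Furstenberg's lemma [F]: if a connected semisimple group without compact factors acts linearly on a finite dimensional real vector space, then every invariant probability measure on a Grassmannian is supported on invariant subspaces.

**Proof of Theorem 1.** Let $E$ be the spectral subspace of $\Delta$ for $[0,c]$, and assume $E\ne0$. For $f\in E$,
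$$\|\pi(g)f-f\|_2\le C(g)\sqrt c\,\|f\|_2,\tag{8.1}$$
with $C(g)$ locally bounded and independent of $\Gamma$. Each $A_i$ preserves $E$. So for small $c=c(G)$, the space $E$ lies in the spectral subspace of every $A_i$ for $[e^{-\varepsilon},1]$. In particular $\|A_i\|\ge e^{-\varepsilon}$.

We claim that, for small $c$, every $p_i(\Gamma)$ is dense. Take $i=1$. If $p_1(\Gamma)$ is discrete, with fundamental domain $D\subset G_1$, then $D\times G'$ is a fundamental domain for $\Gamma$, by injectivity. Then $\pi|_{G'}$ is a multiple of the regular representation, and $\|A_2\|\le e^{-c_0}$, which is impossible.

Suppose instead that the Lie algebra $\mathfrak l$ of $\overline{p_1(\Gamma)}$ is neither $0$ nor $\mathfrak g$. Then $g\Gamma\mapsto\operatorname{Ad}(g_1)\mathfrak l$ is an equivariant map from $Y$ to the compact space of proper nonzero subspaces of $\mathfrak g$. Push forward the measure $|f|^2m$, where $f\in E$ is a unit vector. If this situation occurred for a sequence of subgroups with $c\to0$, then by (8.1) a weak limit of these measures would be $G_1$-invariant. Since $\mathfrak g$ is simple, this contradicts Furstenberg's lemma. The claim follows.

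Proposition 5, applied with each $G_i$ in the role of $G_1$, now shows that the elements of $E$ are $G$-invariant. So $E$ consists of the constants, and $\Gamma$ is a lattice. ∎

**Proof of Corollary 2.** Co-amenability means that $\pi$ has almost invariant vectors. Smoothing them by a $K$-bi-invariant function shows that $0$ lies in the spectrum of $\Delta$, which Theorem 1 excludes. For the second assertion, let $\delta$ be the critical exponent. By [L2], if $\Gamma$ is torsion free and $\delta\ge h/2$, the bottom of the spectrum is at most $\delta(h-\delta)$. Hence $\delta\le\max(h/2,\,h-c/h)$. ∎

**Proof of Corollary 3.** For simple groups this is the theorem of [SZ], so let the group be $G$ as in §0. We may assume that the space is not a single point and, by ergodicity, that the stabilizers $G_x$ are almost surely nontrivial.

Let $L$ be a proper subproduct of $G$. The map $x\mapsto G_x\cap L$ is invariant under a simple factor commuting with $L$, so it is almost surely constant. Its value is a closed normal subgroup of $G$ that acts trivially. As every simple factor is ergodic, $G_x\cap L=\{1\}$. By Furstenberg's lemma, $\operatorname{Lie}G_x$ is almost surely an ideal, and so it vanishes. Thus $G_x$ is discrete and irreducible.

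By [HT, Theorem 1], if both factors of a product of two locally compact second countable groups are ergodic in a probability measure preserving action, then almost every stabilizer is co-amenable in a closed normal subgroup of the product. Here that subgroup must be $G$, since $G_x$ lies in no proper subproduct. By Corollary 2, $G_x$ is a lattice. An ergodic action of $G$ whose stabilizers are lattices is essentially transitive [SZ, §3]. ∎

**Proof of Corollary 4.** An irreducible lattice projects densely to every proper subproduct, so the vectors fixed by any one simple factor are the constants. The constants also give $\|A_j\|=1$ for every $j$. Apply Proposition 5 with $G_i$ in the role of $G_2$. ∎
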